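\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rat}{\dashrightarrow}

\begin{document}

\title{Rational curves detect pseudosections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}

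\begin{abstract}
A family of rationally connected varieties over a curve has a section.
Graber, Harris, Mazur and Starr proved a converse: if a family has a
section over a suitable test curve in its base, then it contains a
\emph{pseudosection}, that is, a dominating subfamily of rationally connected
varieties. Their test curves have large genus. Rational test curves were
available for abelian schemes and some closely related families.

We prove the converse with rational curves for all families, and find the
optimal degree. For a morphism to $\PP^n$ of relative dimension $d$, every
section over a very general rational curve of degree $d+1$ lies in a
pseudosection. For $d\ge2$ this fails in degree $d$. An analogous theorem
holds over every rationally connected base. Over an arbitrary base we obtain
explicit test curves whose genus is at most linear in $d$.

The proof rests on a lower bound for heights. Unless a fibration with
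non-uniruled fibres is birationally a product, sections which sweep it out
over general rational curves of degree $e$ have relative canonical degree
at least $e$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\CC$. Schemes are separated and, apart from schemes of
morphisms, of finite type; varieties are integral. A variety is called
rationally connected, or uniruled, if a smooth projective model of it is. A
point is rationally connected and is not uniruled. The \emph{relative
dimension} of a morphism is the dimension of its generic fibre. ``Very
general'' means outside a countable union of proper closed subsets.

\subsection{Sections and pseudosections}
Let $\pi\colon X\to B$ be a morphism to a variety, and let $h\colon C\to B$
be a map from an irreducible curve. A \emph{section of $\pi$ over $h$} is a
rational map $s\colon C\rat X$ with $\pi\circ s=h$.

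\begin{definition}[\cite{GHMS}]
A \emph{pseudosection} of $\pi$ is a closed subvariety $Z\subset X$ which
dominates $B$ and whose general fibre over $B$ is rationally connected.
\end{definition}

Graber, Harris and Starr \cite{GHS} proved that a proper morphism to a smooth
curve with rationally connected general fibre has a section. So a proper
morphism with a pseudosection has a section over every curve through a
general point of $B$. Graber, Harris, Mazur and Starr \cite{GHMS} proved that
nothing else accounts for such sections. For every $B$ and $d$ they
constructed a bounded family of curves in $B$ with the following property: a
proper morphism of relative dimension at most $d$ which has a section over a
very general member has a pseudosection.

Their argument depends on reducible curves which contain many cycles, and the
resulting test curves have large genus even for $B=\PP^n$. This leaves the
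problem of whether \emph{rational} curves are enough, and if so, of which
degree. Graber and Starr \cite{GS} solved it for abelian schemes, and Qu
\cite{Qu1,Qu2} for schemes finite over an abelian scheme and some related
classes. We solve it for arbitrary families.

\subsection{Rational test curves}

\begin{theorem}\label{th:Pn}
Let $\pi\colon X\to\PP^n$ be a morphism of relative dimension at most $d$,
and let $e>d$. If $h\colon\PP^1\to\PP^n$ is a very general map of degree $e$,
then every section of $\pi$ over $h$ is contained in a pseudosection.

In particular, a proper morphism to $\PP^n$ of relative dimension $d$ has a
pseudosection if and only if it has a section over a very general rational
curve of degree $d+1$.
\end{theorem}

No assumption is made on the fibres or on their degenerations, and the bound
depends on $d$ alone. Thus conics test all families of curves, and rational
cubics test all families of surfaces.

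The bound is optimal. For every $n\ge1$ and $d\ge2$ the first assertion is
false with $e=d$ (Example~\ref{ex:secant}). For $n>d\ge1$ there is even a
family of relative dimension $d$ which has a section over \emph{every}
rational curve of degree at most $d$ and has no pseudosection
(Example~\ref{ex:diagonal}).

\subsection{Other bases}
Let $B$ be smooth, projective and rationally connected. The role of the lines
is played by a \emph{Lefschetz family} $M$. This is a component of
$\Mor(\PP^1,B)$ whose general member is very free and does not disconnect any
given connected cover of an open subset of $B$
(Definition~\ref{def:lef}). By a theorem of Koll\'ar, every such $B$ carries
a Lefschetz family. Let $M_e$ be the component of $\Mor(\PP^1,B)$ which
contains the $e$-fold covers of general members of $M$.

\begin{theorem}\label{th:main}
Let $B$ be a smooth projective rationally connected variety of positive
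dimension, and let $M$ be a Lefschetz family on $B$. Let $\pi\colon X\to B$
be a morphism of relative dimension at most $d$, and let $e>d$. Then every
section of $\pi$ over a very general $h\in M_e$ is contained in a
pseudosection.
\end{theorem}

Theorem~\ref{th:Pn} is the case where $M$ is the family of lines.

An arbitrary base need not contain rational curves. However, any variety $B$
of dimension $n\ge1$ has a dominant rational map $\rho\colon B\rat\PP^n$, of
some degree $\delta$. Choose dense open subsets $B^\circ\subset B$ and
$U\subset\PP^n$ such that $\rho\colon B^\circ\to U$ is finite and \'etale.
For $h\colon\PP^1\to\PP^n$ put $C_h=B^\circ\times_U h^{-1}(U)$.

\begin{theorem}\label{th:any}
Let $\pi\colon X\to B$ be a morphism of relative dimension at most $d$, and
let $e>\delta d$. For a very general $h$ of degree $e$ the curve $C_h$ is
irreducible, and every section of $\pi$ over $C_h\to B$ is contained in a
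pseudosection.
\end{theorem}

If $\PP^n\smallsetminus U$ lies in a hypersurface of degree $b$, then by the
Hurwitz formula the genus $g$ of $C_h$ satisfies
$2g-2\le-2\delta+(\delta-1)be$. Taking $e=\delta d+1$ gives an effective form
of the theorem of \cite{GHMS}, with genus at most linear in $d$.

\subsection{Heights}
Here is why the threshold is $d+1$. Standard reductions lead to a fibration
$W\to B$ with non-uniruled fibres of dimension at most $d$, which is swept
out by sections $s$ over general members of $M_e$. Consider the height
$K_{W/B}\cdot s$. The sections have at least as many parameters as the curves
below them, and this says exactly that the height is at most the dimension of
the fibres.

On the other hand, suppose that $W$ is not birationally a product over $B$.
Then we show that
\[
K_{W/B}\cdot s\ge e .
\]
Pseudo-effectivity of $K_{W/B}$ would give only $K_{W/B}\cdot s\ge0$. The
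gain of $1$ over each member of $M$ comes from a dichotomy for fibrations
over $\PP^1$. One cannot add up these gains by degenerating $s$, since its
limit may lie in a special locus of $W$. Instead we record them in vector
bundles on $B$, namely direct images of twisted pluricanonical bundles. A
lower bound for the splitting type of such a bundle is multiplied by $e$ on
an $e$-fold cover, and it persists when the cover is deformed.

For $e>d$ the two estimates force $W$ to be birationally a product. The
slices of this product give the pseudosections.

\subsection{Plan of the paper}
Section~\ref{s:lef} introduces Lefschetz families. Section~\ref{s:ex} gives
the examples which show that the degree is optimal. Section~\ref{s:line}
treats fibrations over $\PP^1$, and Section~\ref{s:height} proves the lower
bound for heights. The three theorems above are deduced in
Section~\ref{s:pseudo}.

\subsection{Earlier approaches}
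The notion of a pseudosection, and the reduction to non-uniruled fibres by
the relative maximal rationally connected fibration, come from \cite{GHMS}.
The rest of the proof there is an induction on $d$, in which $d+1$ triangles
of curves are attached to the previous test curve and bend-and-break is
applied. We do not use this construction.

For abelian schemes, Fakhruddin \cite{Fak} found test curves which do not
depend on the scheme. Graber and Starr \cite{GS} showed that conics, and
their preimages under a map such as $\rho$, suffice. Qu \cite{Qu1,Qu2}
extended their method by means of pseudo-N\'eron models, using rational curves
of large degree. These results concern special fibres, and for such fibres
they say more than ours in some respects: they include uniqueness of the
extended section, and for abelian schemes the degree does not grow with $d$.
Our examples show that for general families it must grow.

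The pseudo-effectivity of $K_{W/B}$ for non-uniruled fibres is well known;
see for instance \cite{Cam}. For a surface fibred over $\PP^1$, positivity of
the canonical class plus a fibre is a familiar tool \cite{TTZ}. Our proof of
its higher-dimensional analogue, Proposition~\ref{pr:dich}, is a standard
type of argument with a Mori fibre space; compare \cite[\S8]{DHP}. The main
outside inputs are the minimal model program \cite{BCHM}, the criterion for
uniruledness of \cite{BDPP}, and the extension theorem of Ein and Popa
\cite{EP}, which builds on the work of Siu, Takayama and Hacon--McKernan.

\section{Lefschetz families}\label{s:lef}

This section describes the families of rational curves which serve as test
curves. Its last lemma allows one to pass from triviality along these curves
to triviality over the whole base.

\subsection{Free curves}
Let $Y$ be a smooth projective variety. A map $h\colon\PP^1\to Y$ is
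\emph{free} if $h^*T_Y$ is globally generated, and \emph{very free} if
$h^*T_Y$ is ample. A \emph{family} of maps is a variety $S$ with a morphism
$S\times\PP^1\to Y$; it \emph{sweeps} $Y$ if this morphism is dominant. We
use the following facts from \cite[II.3]{Kol96}.
\begin{enumerate}
\item[(F1)] At a free map $h$ the scheme $\Mor(\PP^1,Y)$ is smooth of
dimension $-K_Y\cdot h+\dim Y$, and the evaluation morphism to $Y$ is smooth
along $\{h\}\times\PP^1$.
\item[(F2)] A general member of a family which sweeps $Y$ is free.
\item[(F3)] A general deformation of a free map avoids any given closed
subset of codimension at least $2$.
\item[(F4)] If a component $M$ of $\Mor(\PP^1,Y)$ contains a very free map,
then $(h,t,t')\mapsto(h(t),h(t'))$ is a dominant map
$M\times\PP^1\times\PP^1\to Y\times Y$.
\end{enumerate}

\subsection{Covers}
Let $B$ be a smooth projective variety of dimension $n\ge1$. Let $M$ be an
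irreducible component of $\Mor(\PP^1,B)$, with its reduced structure, which
contains a very free map. Consider the composites $h\circ\varphi$, where
$h\in M$ is very free and $\varphi\colon\PP^1\to\PP^1$ has degree $e\ge1$.
They are very free and are parameterized by an irreducible variety. By (F1)
they lie in a single component of $\Mor(\PP^1,B)$, which we denote by $M_e$.
Note that $M_1=M$.

\begin{definition}\label{def:lef}
The component $M$ is a \emph{Lefschetz family} if, for every dense open
$B^\circ\subset B$ and every connected finite \'etale cover $B'\to B^\circ$,
the pullback of $B'$ to $h^{-1}(B^\circ)$ is connected for general $h\in M$.
\end{definition}

\begin{example}
By Bertini's theorem the lines in $\PP^n$ form a Lefschetz family. In this
case $M_e$ consists of all maps of degree $e$.
\end{example}

\begin{lemma}\label{lm:conn}
Let $S$ be a family of maps $\PP^1\to B$, and let $B'\to B^\circ$ be a finite
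\'etale cover. If the pullback of $B'$ along one member $h_0$ of $S$ is
nonempty and connected, then so is its pullback along a general member.
\end{lemma}

\begin{proof}
Suppose not. Then there is a smooth connected curve $T\to S$ whose image
contains $h_0$ and whose general point gives a disconnected pullback. Let
$Q\subset T\times\PP^1$ be the preimage of $B^\circ$, and let $Q'\to Q$ be
the induced cover. After replacing $T$ by a finite cover, the generic fibre
of $Q'\to T$ is disconnected. Since $Q'$ is smooth, $Q'$ itself is then
disconnected. Each of its components is finite and \'etale over the connected
variety $Q$, so it maps onto $Q$. Hence the pullback along $h_0$ is
disconnected, a contradiction.
\end{proof}

\begin{proposition}\label{pr:lef}
Every smooth projective rationally connected variety $B$ of positive dimension
has a Lefschetz family. If $M$ is a Lefschetz family, then so is $M_e$ for
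every $e\ge1$.
\end{proposition}

\begin{proof}
By \cite[Theorem 6 and Corollary 7]{Kol03}, there is a family of very free
curves which sweeps $B$ and has the following property: for every variety
$B'$ dominating $B$, the fibre product of $B'$ with a general member is
irreducible. By Lemma~\ref{lm:conn}, the component of $\Mor(\PP^1,B)$ which
contains this family is a Lefschetz family.

For the second assertion fix $B'\to B^\circ$. Take a very free $h\in M$ whose
pullback cover $C\to h^{-1}(B^\circ)$ is nonempty and connected. Take
$\varphi$ of degree $e$ which is totally ramified over a point of
$h^{-1}(B^\circ)$. Since $C$ is unramified there, every component of the
pullback of $C$ along $\varphi$ has degree at least $e$ over $C$. So this
pullback is connected, and Lemma~\ref{lm:conn} applies to $M_e$ with
$h_0=h\circ\varphi$.
\end{proof}

\subsection{Maps into an orbit}
Let an algebraic group $G$ act on a scheme $\mathcal H$, and let
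$\beta\colon B^\circ\to\mathcal H$ be a morphism from a dense open subset of
$B$. We say that $\beta$ \emph{splits along} $h\colon\PP^1\to B$ if $h$ meets
$B^\circ$ and $\beta(h(t))=\gamma(t)\cdot y$ for general $t$, for some point
$y\in\mathcal H$ and some rational map $\gamma\colon\PP^1\rat G$.

\begin{lemma}\label{lm:orbit}
Let $M$ be a Lefschetz family. Suppose that every point $\beta(b)$ has finite
stabilizer, and that $\beta$ splits along a Zariski dense set of members of
$M$. Then there are $y\in\mathcal H$ and $\gamma\colon B\rat G$ with
$\beta(b)=\gamma(b)\cdot y$ for general $b$.
\end{lemma}

\begin{proof}
The set of pairs $(b,b')$ such that $\beta(b)$ and $\beta(b')$ lie in one
orbit is constructible. If $\beta$ splits along $h$, this set contains
$(h(t),h(t'))$ for general $t,t'$. By (F4) it is dense in $B\times B$. Hence
there is a point $y=\beta(b_0)$ whose orbit contains $\beta(b)$ for general
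$b$.

Give $I=\{(b,\gamma)\in B^\circ\times G:\beta(b)=\gamma\cdot y\}$ its reduced
structure. The projection $I\to B^\circ$ is dominant and has finite fibres.
After shrinking $B^\circ$ it is a finite \'etale cover. Choose $h\in M$ which
meets $B^\circ$, along which $\beta$ splits, and along which every connected
component of $I$ has connected pullback. This is possible because the first
and last conditions hold for general $h$. The splitting gives a rational
section of the pullback of $I$. So some component of $I$ has degree $1$ over
$B^\circ$, and this component is the graph of the required map $\gamma$.
\end{proof}

\section{Examples in degree $d$}\label{s:ex}

The two examples below show that the inequality $e>d$ in
Theorem~\ref{th:Pn} cannot be weakened. They are not used in the proofs. The
first is based on the valuation argument which shows that Tsen's theorem is
sharp.

\subsection{Diagonal hypersurfaces}

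\begin{example}\label{ex:diagonal}
Let $n>d\ge1$. Define $X\subset\PP^n\times\PP^{d+1}$ by
\[
y_0x_0^{d+2}+y_1x_1^{d+2}+\dots+y_{d+1}x_{d+1}^{d+2}=0 ,
\]
where $y_0,\dots,y_n$ are the coordinates on $\PP^n$. The projection to
$\PP^n$ has relative dimension $d$. If $h$ has degree at most $d$, the $d+2$
binary forms $y_0\circ h,\dots,y_{d+1}\circ h$ satisfy a nontrivial linear
relation, with coefficients $a_i$, say. Solving $x_i^{d+2}=a_i$ gives a
section over $h$.

Suppose that there is a pseudosection. By \cite{GHS} there is then a section
over the curve $y_i=c_it^i$, $0\le i\le n$, for general constants $c_i$. But
in the sum $\sum_{i\le d+1}c_it^ix_i(t)^{d+2}$ the orders at $t=0$ of the
nonzero terms are distinct modulo $d+2$. So the sum vanishes only if all
$x_i(t)$ vanish. Hence there is no pseudosection.
\end{example}

\subsection{Secant lines}

\begin{example}\label{ex:secant}
Let $d\ge2$, and let $G_0,G_1$ be general forms of degree $d+2$ on
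$\PP^{d+1}$. Put
\[
X=\{y_1G_0=y_0G_1\}\subset\PP^1\times\PP^{d+1}.
\]
The smooth fibres of $X\to\PP^1$ have dimension $d$ and trivial canonical
class, so they are not uniruled. We claim that over a very general map
$(a:b)\colon\PP^1\to\PP^1$ of degree $d$ there is a section which lies in no
pseudosection.

The sections come from linear embeddings $\ell\colon\PP^1\to\PP^{d+1}$ with
\begin{equation}\label{eq:secant}
b\cdot(G_0\circ\ell)-a\cdot(G_1\circ\ell)=0 .
\end{equation}
First we construct one solution, for special $G_0,G_1$, at which the
derivative of the left side with respect to $\ell$ is surjective. Let $S^k$
be the space of forms of degree $k$ in $u,v$. Use coordinates
$u,v,x_1,\dots,x_d$ on $\PP^{d+1}$, and take
\[
\ell=(u:v:0:\dots:0),\qquad G_0=qa+\sum x_ig_i,\qquad G_1=qb+\sum x_ig_i' .
\]
Here $a,b\in S^d$ and $q\in S^2$ are general, and $g_i,g_i'\in S^{d+1}$. Let
$J\in S^{2d-2}$ be the Jacobian of $a,b$. The form $qJ$ has $2d$ distinct
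roots. By Euler's formula, the variations of the first two coordinates of
$\ell$ contribute the subspace $qJ\cdot S^2\subset S^{2d+2}$ to the image of
the derivative. The variations of $x_i$ contribute $w_i\cdot S^1$, where
$w_i=bg_i-ag_i'$. Since $a,b$ are coprime, $w_i$ can be any element of
$S^{2d+1}$. Divide the roots of $qJ$ into $d$ pairs, and choose $w_i$ to be
nonzero on the $i$-th pair and zero at the other roots. The quotient
$S^{2d+2}/qJ\cdot S^2$ is the space of functions on the $2d$ roots, so the
derivative is surjective.

By the implicit function theorem, \eqref{eq:secant} has a nearby solution for
all nearby $G_0,G_1,a,b$. Such a solution is a secant line of
$\Gamma=\{G_0=G_1=0\}$. For general $G_0,G_1$ the variety $\Gamma$ is
irreducible, nondegenerate and of codimension $2$. So its parameterized secant
lines form an irreducible family which sweeps $\PP^{d+1}$. We have just seen
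that this family dominates the space of maps $(a:b)$ of degree $d$.

Therefore a very general $(a:b)$ has a section $s=((a:b),\ell)$ which passes
through a very general point of $X$. No rational curve in a fibre passes
through this point. Hence a pseudosection containing $s$ would have relative
dimension $0$, and so degree $1$ over $\PP^1$. This is impossible, because the
image of $s$ has degree $d\ge2$ over $\PP^1$.

For $n>1$ use the same equation in $\PP^n\times\PP^{d+1}$. A very general
curve $h$ of degree $d$ projects under $(y_0:y_1)$ to a very general map
$(a:b)$, and $(h,\ell)$ is a section over $h$. Suppose that it lies in a
pseudosection $Z$. The general fibre of $Z\rat\PP^1$ is fibred in rationally
connected varieties over $\PP^{n-1}$, so it is rationally connected by
\cite{GHS}. The image of $Z$ in $X$ is then a pseudosection containing $s$,
which has been excluded.
\end{example}

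\section{Fibrations over the line}\label{s:line}

We now prove that a fibration over $\PP^1$ with non-uniruled fibres either is
birationally a product, or has uniformly positive twisted pluricanonical
direct images. We also compute these direct images in the product case.

\begin{definition}
A \emph{fibration} is a surjective morphism $f\colon W\to B$ of smooth
projective varieties with connected fibres. It is \emph{birationally trivial}
if $W$ is birational over $B$ to $F\times B$ for some smooth projective
variety $F$. We write $K_{W/B}=K_W-f^*K_B$.
\end{definition}

In this section $g\colon V\to\PP^1$ is a fibration with general fibre $H$.
Thus $K_{V/\PP^1}\sim K_V+2H$. We fix an ample Cartier divisor $A$ on $V$ and
put
\[
D_m=mK_{V/\PP^1}+A,\qquad m\ge1 .
\]

\subsection{The dichotomy}

\begin{proposition}\label{pr:dich}
Suppose that $H$ is not uniruled. Then either $K_V+H$ is pseudo-effective, or
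$g$ is birationally trivial.
\end{proposition}

\begin{proof}
We may assume that $\dim V\ge2$ and that $K_V+H$ is not pseudo-effective. For
two general fibres $H_1,H_2$ the pair $(V,\frac12(H_1+H_2))$ is klt. By
\cite[Corollary 1.3.3]{BCHM}, a minimal model program for this pair ends with
a Mori fibre space. So there are a birational contraction $V\rat V'$ to a
normal $\QQ$-factorial projective variety, and a contraction
$p\colon V'\to Y$ with $\dim Y<\dim V'$, such that
\begin{equation}\label{eq:mfs}
-(K_{V'}+H')\quad\text{is $p$-ample.}
\end{equation}
Here $H'$ is the strict transform of a general fibre $H$. It is a prime
divisor birational to $H$, and it moves in a pencil without fixed components.

We claim that $p|_{H'}$ is generically finite. Suppose not, and let
$\nu\colon T\to H'$ be the normalization. By adjunction
\cite[\S4.1]{Kol13},
\[
\nu^*(K_{V'}+H')\sim_\QQ K_T+\Delta
\]
with an effective $\QQ$-divisor $\Delta$. Let $C$ be a general complete
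intersection curve in a general fibre of $T\to p(H')$. Such curves cover $T$,
lie in its smooth locus, and are not contained in the support of $\Delta$. By
\eqref{eq:mfs},
\[
K_T\cdot C\le\nu^*(K_{V'}+H')\cdot C<0 .
\]
By the theorem of Miyaoka and Mori \cite{MM}, a rational curve passes through
every point of $C$. So $T$ is uniruled, contrary to the assumption on $H$.
This proves the claim.

It follows that $\dim Y=\dim V'-1$ and that $H'$ dominates $Y$. The singular
locus of $V'$ and the base locus of the pencil have codimension at least $2$,
so a general fibre $\Phi$ of $p$ avoids both. Thus $\Phi$ is a smooth curve,
$K_{V'}\cdot\Phi=2g(\Phi)-2$, and $H'\cdot\Phi$ is a positive integer. Now
\eqref{eq:mfs} forces $g(\Phi)=0$ and $H'\cdot\Phi=1$. The pencil therefore
maps $\Phi$ isomorphically onto $\PP^1$. Hence $(p,g)\colon V\rat
Y\times\PP^1$ is birational.
\end{proof}

\subsection{Direct images in the pseudo-effective case}
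We use the following extension theorem \cite[Theorem A and Corollary D]{EP}.
Let $V$ be a smooth projective variety, $H\subset V$ a smooth irreducible
divisor, and $A'$ an ample $\QQ$-divisor such that $K_V+H+A'$ is
pseudo-effective. Let $m\ge1$ be such that $L=m(K_V+H+A')$ is Cartier. Then
the restriction
\[
H^0(V,\OO_V(\ell L))\longrightarrow H^0(H,\OO_H(\ell L))
\]
is surjective for all $\ell\ge1$.

\begin{proposition}\label{pr:pos}
If $K_V+H$ is pseudo-effective, then for all $m,\ell\ge1$ the vector bundle
$g_*\OO_V(\ell D_m)$ is a direct sum of line bundles of degree at least
$\ell m$.
\end{proposition}

\begin{proof}
Apply the extension theorem with $A'=A/m$, so that $L=m(K_V+H)+A$. For
general $H$ the space $H^0(H,\OO_H(\ell L))$ is the corresponding fibre of the
bundle $g_*\OO_V(\ell L)$. So this bundle is generated by global sections at a
general point, and all its summands have nonnegative degree. Since
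$D_m\sim L+mH$, the projection formula finishes the proof.
\end{proof}

\subsection{Direct images in the trivial case}
If $g$ is birationally trivial, its fibres need not be isomorphic: one may
blow up a moving centre in a product. The next proposition shows that this
variation disappears in the projective models defined by $D_m$ for large $m$.

\begin{proposition}\label{pr:triv}
Suppose that $g$ is birationally trivial. There is $m_0$ with the following
property. Let $m\ge m_0$ and $\ell\ge1$, and suppose that
$E=g_*\OO_V(\ell D_m)$ is nonzero. Then there is an isomorphism
$\PP(E)\simeq\PP^N\times\PP^1$ over $\PP^1$ which carries the closure of the
image of the natural map $V\rat\PP(E)$ to $Y\times\PP^1$, for a subvariety
$Y\subset\PP^N$.
\end{proposition}

\begin{proof}
Choose a smooth projective $\widetilde V$ with birational morphisms
$p\colon\widetilde V\to V$ and $q\colon\widetilde V\to F\times\PP^1$ over
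$\PP^1$. Denote the pullback of $K_F$ to $F\times\PP^1$ again by $K_F$. Then
\[
K_{\widetilde V/\PP^1}\sim p^*K_{V/\PP^1}+R_p\sim q^*K_F+R_q ,
\]
where $R_p$ and $R_q$ are effective and exceptional for $p$ and $q$
respectively. Since $F\times\PP^1$ is smooth, every $q$-exceptional prime
divisor occurs in $R_q$. Write $p^*A=q^*A'+R$, where $A'=q_*p^*A$ and $R$ is
$q$-exceptional. Choose $m_0$ such that $m_0R_q+R$ is effective. For
$m\ge m_0$,
\[
p^*D_m+mR_p\sim q^*(mK_F+A')+(mR_q+R).
\]
On each side the last summand is effective and exceptional. Hence $\ell D_m$
and $\ell(mK_F+A')$ have the same direct image on $\PP^1$, and they define the
same rational map to its projectivization.

Now $\Pic(F\times\PP^1)=\Pic F\oplus\mathbb Z$. So
$\OO(mK_F+A')\simeq L\boxtimes\OO(k)$ for a line bundle $L$ on $F$ and an
integer $k$. Therefore $E\simeq H^0(F,L^{\otimes\ell})\otimes\OO(\ell k)$. The
rational map is the product of the map given by $|L^{\otimes\ell}|$ on $F$
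and the identity of $\PP^1$.
\end{proof}

\section{Heights of sections}\label{s:height}

Throughout this section $B$ is a smooth projective variety of dimension
$n\ge1$ with a Lefschetz family $M$, and $f\colon W\to B$ is a fibration. We
bound the heights of sweeping families of sections from above and from below.

\begin{definition}
A family $S$ of maps $s\colon\PP^1\to W$ is \emph{sweeping of level $e$} if
it sweeps $W$, and $s\mapsto f\circ s$ is a dominant morphism $S\to M_e$.
Its \emph{height} is the number $K_{W/B}\cdot s$, which does not depend on
$s\in S$.
\end{definition}

\subsection{The upper bound}

\begin{lemma}\label{lm:upper}
The height of a sweeping family of any level is at most $\dim W-n$.
\end{lemma}

\begin{proof}
Let $s\in S$ be general, and put $h=f\circ s$. Both maps are free, by (F2).
The component of $\Mor(\PP^1,W)$ through $s$ contains the image of $S$, so it
dominates $M_e$. By (F1),
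\[
-K_W\cdot s+\dim W\ge-K_B\cdot h+n .
\]
This is the required inequality.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{th:height}
Suppose that the general fibre of $f$ is not uniruled, and that $f$ is not
birationally trivial. Then every sweeping family of level $e$ has height at
least $e$.
\end{theorem}

\begin{proof}
Fix an ample Cartier divisor $A$ on $W$, and put $D_m=mK_{W/B}+A$. The
canonical class of a non-uniruled smooth projective variety is
pseudo-effective \cite[Corollary 0.3]{BDPP}. So $D_m$ is big on the generic
fibre of $f$. For each $m\ge1$ choose $\ell_m\ge1$ such that the linear system
$|\ell_mD_m|$ on the generic fibre is birational onto its image, and put
\[
E_m=f_*\OO_W(\ell_mD_m).
\]
This is a nonzero torsion-free sheaf. It is locally free outside a closed
subset $\Sigma_m\subset B$ of codimension at least $2$.

For $h\in M$ let $g_h\colon V_h=W\times_B\PP^1\to\PP^1$ be the pullback of $f$
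along $h$. We keep the names $A$ and $D_m$ for the pullbacks of these divisors
to $V_h$.

\begin{lemma}\label{lm:bc}
For a very general $h\in M$ the following hold.
\begin{enumerate}
\item The morphism $g_h$ is a fibration with non-uniruled general fibre, $A$
is ample on $V_h$, and $K_{V_h/\PP^1}$ is the pullback of $K_{W/B}$.
\item For every $m$, the curve $h$ avoids $\Sigma_m$, and the base change map
$h^*E_m\to g_{h*}\OO_{V_h}(\ell_mD_m)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M^\circ\subset M$ be the open set of free maps. By (F1) the evaluation
$M^\circ\times\PP^1\to B$ is smooth. So
$\mathcal V=W\times_B(M^\circ\times\PP^1)$ is smooth, and its relative
canonical class over $M^\circ\times\PP^1$ is the pullback of $K_{W/B}$. Now
$V_h$ is the fibre of $\mathcal V\to M^\circ$ over $h$. For general $h$ it is
smooth, and adjunction gives the formula for its canonical class. It is
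connected because the fibres of $f$ are connected. The curve $h$ passes
through a general point of $B$, and $V_h\to W$ is finite. This proves (1).

The first part of (2) is (F3). The formation of $E_m$ commutes with the flat
base change to $M^\circ\times\PP^1$. By generic flatness, it then commutes
with restriction to $\{h\}\times\PP^1$ for $h$ in a dense open subset of
$M^\circ$. There are only countably many values of $m$.
\end{proof}

\begin{lemma}\label{lm:nontriv}
For a very general $h\in M$ the fibration $g_h$ is not birationally trivial.
\end{lemma}

\begin{proof}
Fix $m$, and let $N+1$ be the rank of $E_m$. Choose a dense open
$B_m\subset B$ over which $f$ is smooth, and over which $E_m$ is free and
commutes with base change. Fix a basis of $E_m$ there. Let
$\mathcal Y\subset\PP^N\times B_m$ be the closure of the image of the natural
rational map from $W$. It is birational to $W$ over $B$. After shrinking
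$B_m$, the family $\mathcal Y$ is flat, and its fibre $Y_b$ is the image of
the fibre $W_b$ under the complete linear system $|\ell_mD_m|_{W_b}|$. We may
also assume that every $Y_b$ is birational to $W_b$ and is not uniruled. We
obtain a morphism $\beta_m\colon b\mapsto[Y_b]$ from $B_m$ to a Hilbert scheme
of $\PP^N$, on which $G=\PGL_{N+1}$ acts.

The stabilizer of $[Y_b]$ is a linear algebraic group. It acts faithfully on
$Y_b$, because $Y_b$ is irreducible and spans $\PP^N$. If it had positive
dimension, it would contain $\mathbb G_a$ or $\mathbb G_m$, and the orbits of
this subgroup would make $Y_b$ uniruled. So the stabilizer is finite.

Suppose that $\beta_m$ splits along a dense set of members of $M$. By
Lemma~\ref{lm:orbit}, $\mathcal Y$ is then a product over a dense open subset
of $B$. So $f$ is birationally trivial, contrary to our assumption. Thus, for
each $m$, the curves along which $\beta_m$ splits lie in a proper closed subset
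of $M$.

Take $h$ outside all these subsets, which meets every $B_m$ and satisfies
Lemma~\ref{lm:bc}. If $g_h$ were birationally trivial, then for large $m$
Proposition~\ref{pr:triv} would give an isomorphism
$\PP(h^*E_m)\simeq\PP^N\times\PP^1$ which carries $Y_{h(t)}$, for general $t$,
to a fixed variety $Y$. Comparing it with the chosen basis of $E_m$, we would
get a rational map $\gamma\colon\PP^1\rat G$ with
$\beta_m(h(t))=\gamma(t)\cdot[Y]$. So $\beta_m$ would split along $h$,
contrary to the choice of $h$.
\end{proof}

We return to the theorem. Fix a very free $h_0\in M$ for which both lemmas
hold. By Propositions~\ref{pr:dich} and~\ref{pr:pos}, for every $m$ all
summands of $h_0^*E_m$ have degree at least $\ell_mm$.

Fix $m$, and let $\varphi\colon\PP^1\to\PP^1$ have degree $e$. The map
$h=h_0\circ\varphi$ lies in $M_e$ and avoids $\Sigma_m$. All summands of
$h^*E_m$ have degree at least $\ell_mme$. Equivalently,
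\begin{equation}\label{eq:van}
H^1\bigl(\PP^1,\,h^*E_m\otimes\OO(-\ell_mme-1)\bigr)=0 .
\end{equation}
Avoiding $\Sigma_m$ is an open condition on $h$. Among the maps which avoid
$\Sigma_m$, condition \eqref{eq:van} is open by semicontinuity. Hence both
conditions hold for a general $h\in M_e$.

Now let $S$ be a sweeping family of level $e$, and let $s\in S$ be general.
Then $h=f\circ s$ avoids $\Sigma_m$ and satisfies \eqref{eq:van}. The
evaluation $f^*E_m\to\OO_W(\ell_mD_m)$ is surjective on a dense open subset of
$W$, and $s$ meets this subset because $S$ sweeps $W$. Pulling back by $s$
gives a nonzero homomorphism
\[
h^*E_m\longrightarrow s^*\OO_W(\ell_mD_m).
\]
The line bundle on the right therefore has degree at least $\ell_mme$.
Dividing by $\ell_mm$, we get
\[
K_{W/B}\cdot s+\frac1m\,A\cdot s\ge e .
\]
The two intersection numbers are constant on $S$, so this holds for all $m$
with the same numbers. Let $m\to\infty$.
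\end{proof}

Together with Lemma~\ref{lm:upper}, the theorem gives a criterion for
triviality.

\begin{corollary}\label{cor:triv}
Suppose that the general fibre of $f$ is not uniruled. If $W$ has a sweeping
family of level $e>\dim W-n$, then $f$ is birationally trivial.\qed
\end{corollary}

\section{Construction of pseudosections}\label{s:pseudo}

It remains to deduce the theorems of the introduction from
Corollary~\ref{cor:triv}.

\subsection{One family of sections}
Keep the notation of Theorem~\ref{th:main}; in particular $e>d$.

\begin{proposition}\label{pr:family}
Suppose that $X$ is projective. Let $S$ be a family of maps
$s\colon\PP^1\to X$ such that $s\mapsto\pi\circ s$ is a dominant morphism
$S\to M_e$. Then a general member of $S$ is contained in a pseudosection.
\end{proposition}

\begin{proof}
We may shrink $S$ whenever convenient, so assume that it is smooth. Let
$Z\subset X$ be the closure of the image of $S\times\PP^1$. This variety
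dominates $B$, so $\dim Z\le\dim B+d$. Let $\mu\colon\widetilde Z\to Z$ be
any projective resolution. The induced rational map
$S\times\PP^1\rat\widetilde Z$ is defined outside codimension $2$. After
shrinking $S$ it is a morphism. So we may regard $S$ as a family of maps which
sweeps $\widetilde Z$. This remains true when $\widetilde Z$ is replaced by a
higher model.

Let $\widetilde Z\to B'\to B$ be the Stein factorization. Over a dense open
subset of $B$, the morphism $B'\to B$ is a connected finite \'etale cover. It
has a section over a general member of $M_e$. Since $M_e$ is a Lefschetz
family by Proposition~\ref{pr:lef}, the cover has degree $1$. Thus $B'=B$, and
$\widetilde Z\to B$ is a fibration.

Take its relative maximal rationally connected fibration
\cite[IV.5]{Kol96}. After blowing up $\widetilde Z$, we obtain fibrations
\[
\widetilde Z\xrightarrow{\ q\ }W\xrightarrow{\ f\ }B
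\]
such that the general fibre of $q$ is rationally connected and, by
\cite[Corollary 1.4]{GHS}, the general fibre of $f$ is not uniruled. The maps
$q\circ s$ form a sweeping family of level $e$ on $W$, and
$\dim W-\dim B\le d<e$. By Corollary~\ref{cor:triv}, $W$ is birational over
$B$ to $F\times B$. Here $F$ is a smooth projective variety which is not
uniruled. After another blow-up of $\widetilde Z$ we have a fibration
$r\colon\widetilde Z\to F\times B$ over $B$ with rationally connected general
fibre.

The composites $\PP^1\xrightarrow{s}\widetilde Z\to F$ sweep $F$. Since $F$ is
not uniruled, they are constant. So a general $s$ lies in the fibre
$\widetilde Z_x$ of $\widetilde Z\to F$ over a general point $x\in F$. This
fibre is smooth and connected. Its general fibre over $B$ is a general fibre
of $r$, and hence is rationally connected. Moreover, $\widetilde Z_x$ meets
the open set on which $\mu$ is an isomorphism. Therefore
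$\mu(\widetilde Z_x)$ is a pseudosection, and it contains $s$.
\end{proof}

\subsection{Rationally connected bases}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:Pn}]
First suppose that $X$ is projective, so that sections over $h$ are
morphisms. The maps $s\in\Mor(\PP^1,X)$ with $\pi\circ s\in M_e$ form a
countable union of varieties. Apply Proposition~\ref{pr:family} and noetherian
induction to each of them. We find that the maps $s$ which lie in no
pseudosection are contained in countably many varieties, none of which
dominates $M_e$. A very general $h\in M_e$ lies outside all their images. This
proves Theorem~\ref{th:main} for projective $X$.

In general, cover $X$ by finitely many affine open subsets $X_i$. Embed each
$X_i$ as a dense open subset of a scheme $\overline X_i$ which is projective
over $B$. The relative dimension of $\overline X_i$ is at most $d$. A section
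$s$ over $h$ sends the generic point of $\PP^1$ into some $X_i$. If $h$ is very
general, then $s$ lies in a pseudosection $Z$ of $\overline X_i$. The closure
of $Z\cap X_i$ in $X$ is a pseudosection of $\pi$ which contains $s$.

For $B=\PP^n$ and $M$ the family of lines, this is the first assertion of
Theorem~\ref{th:Pn}. The second follows from the first and from \cite{GHS}.
\end{proof}

\begin{corollary}
In Theorem~\ref{th:main}, suppose that $\pi$ is proper and that its very
general fibre contains no rational curve. Then every section over a very
general $h\in M_e$ lies in the closure of a rational section $B\rat X$.
\end{corollary}

\begin{proof}
The general fibre of a pseudosection must be a single point.
\end{proof}

\subsection{Arbitrary bases}

\begin{proof}[Proof of Theorem~\ref{th:any}]
By Proposition~\ref{pr:lef}, applied to the lines in $\PP^n$, the curve $C_h$
is irreducible for general $h$. So a section over $C_h$ sends the generic
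point of $C_h$ into one member of a fixed finite affine cover of
$\pi^{-1}(B^\circ)$. Pseudosections of an open subscheme give pseudosections
of $X$ by taking closures. Hence we may assume that $B=B^\circ$ and that $X$
is affine.

Let $R\to U$ be the Weil restriction of $X$ along the finite \'etale cover
$B\to U$; see \cite[\S7.6]{BLR}. Its geometric generic fibre is a product of
$\delta$ geometric generic fibres of $\pi$. So $R\to\PP^n$ has relative
dimension at most $\delta d<e$. By the universal property of $R$, a section
$s$ of $\pi$ over $C_h$ corresponds to a section $s'$ of $R$ over $h$, and $s$
is recovered from $s'$ by the canonical morphism
$\varepsilon\colon R\times_UB\to X$ over $B$.

If $h$ is very general, Theorem~\ref{th:Pn} gives a pseudosection
$Z'\subset R$ which contains $s'$. Consider $Z'\times_UB$. It is \'etale over
$Z'$, so each of its components dominates $B$. Its general fibre over $B$ is a
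general fibre of $Z'\to U$, which is rationally connected and in particular
irreducible. So $Z'\times_UB$ is a variety. Let $Z\subset X$ be the closure of
its image under $\varepsilon$. The general fibre of $Z\to B$ is dominated by a
rationally connected variety, and is therefore rationally connected. Thus $Z$
is a pseudosection of $\pi$, and it contains $s$.
\end{proof}

\begin{thebibliography}{GHMS}

\bibitem[BCHM]{BCHM}
C.~Birkar, P.~Cascini, C.~D. Hacon and J.~McKernan, \emph{Existence of minimal
models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23}
(2010), 405--468.

\bibitem[BLR]{BLR}
S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer,
1990.

\bibitem[BDPP]{BDPP}
S.~Boucksom, J.-P. Demailly, M.~P\u aun and T.~Peternell, \emph{The
pseudo-effective cone of a compact K\"ahler manifold and varieties of negative
Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

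\bibitem[Cam]{Cam}
F.~Campana, \emph{Birational stability of the cotangent bundle},
arXiv:1008.4850.

\bibitem[DHP]{DHP}
J.-P. Demailly, C.~D. Hacon and M.~P\u aun, \emph{Extension theorems,
non-vanishing and the existence of good minimal models}, Acta Math.
\textbf{210} (2013), 203--259.

\bibitem[EP]{EP}
L.~Ein and M.~Popa, \emph{Extension of sections via adjoint ideals}, Math.
Ann. \textbf{352} (2012), 373--408; arXiv:0811.4290.

\bibitem[Fak]{Fak}
N.~Fakhruddin, \emph{Restriction of sections of abelian schemes},
arXiv:math/0310405.

\bibitem[GHMS]{GHMS}
T.~Graber, J.~Harris, B.~Mazur and J.~Starr, \emph{Rational connectivity and
sections of families over curves}, Ann. Sci. \'Ecole Norm. Sup. (4)
\textbf{38} (2005), 671--692.

\bibitem[GHS]{GHS}
T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected
varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[GS]{GS}
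T.~Graber and J.~Starr, \emph{Restriction of sections for families of abelian
varieties}, A celebration of algebraic geometry, Clay Math. Proc. \textbf{18},
Amer. Math. Soc., 2013, 311--327.

\bibitem[Kol96]{Kol96}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol03]{Kol03}
J.~Koll\'ar, \emph{Rationally connected varieties and fundamental groups},
Higher dimensional varieties and rational points, Bolyai Soc. Math. Stud.
\textbf{12}, Springer, 2003; arXiv:math/0203174.

\bibitem[Kol13]{Kol13}
J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge
Univ. Press, 2013.

\bibitem[MM]{MM}
Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of
Math. (2) \textbf{124} (1986), 65--69.

\bibitem[Qu1]{Qu1}
S.~Qu, \emph{Pseudo-N\'eron model and restriction of sections}, with an
appendix by J.~M. Starr, arXiv:1812.00337.

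\bibitem[Qu2]{Qu2}
S.~Qu, \emph{Pseudo-N\'eron model and restriction of sections II,
generalization, examples and applications}, arXiv:1909.07562.

\bibitem[TTZ]{TTZ}
S.-L. Tan, Y.~Tu and A.~G. Zamora, \emph{On complex surfaces with 5 or 6
semistable singular fibers over $\PP^1$}, Math. Z. \textbf{249} (2005),
427--438.

\end{thebibliography}
\end{document}
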